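\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand\Pow{\mathscr{P}}
\newcommand\Bcal{\mathcal{B}}
\newcommand\fin{\mathrm{fin}}
\DeclareMathOperator{\Fix}{Fix}

\title{A Solution of the Katowice Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the Boolean algebras $\Pow(\omega)/\fin$ and $\Pow(\omega_1)/\fin$ are not isomorphic. Equivalently, the \v{C}ech-Stone remainders $\omega^*$ and $\omega_1^*$ are not homeomorphic. This settles the Katowice problem. More generally, for every infinite regular cardinal $\kappa$, isomorphisms between algebras of the form $\Pow(X)/[X]^{<\kappa}$ preserve cardinality. We also show that the weight of a noncompact, locally compact metrizable space is determined by its \v{C}ech-Stone remainder.
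\end{abstract}

\maketitle

\section{Introduction}

The power set algebra of an infinite cardinal $\lambda$ determines $\lambda$: one counts the atoms. The quotient $\Pow(\lambda)/\fin$ has no atoms, and it is far less clear that $\lambda$ can be recovered from it, or from its Stone space $\lambda^*$ of nonprincipal ultrafilters over $\lambda$. The first case was raised at the University of Silesia in the 1970s and is known as the \emph{Katowice problem}.

\begin{question}[Turza\'nski]
Is it consistent that $\Pow(\omega)/\fin$ and $\Pow(\omega_1)/\fin$ are isomorphic?
\end{question}

\noindent
We refer to Nyikos~\cite{Nyikos} for a survey. By work of Frankiewicz~\cite{Frankiewicz} and of Balcar and Frankiewicz~\cite{BF}, the algebras $\Pow(\lambda)/\fin$ and $\Pow(\mu)/\fin$ are nonisomorphic for every other pair of infinite cardinals $\lambda<\mu$.

Research on the remaining pair has concentrated on the consequences of an isomorphism. The most obvious is $2^{\aleph_0}=2^{\aleph_1}$. Balcar and Frankiewicz showed that $\mathfrak d=\aleph_1$ is another, so that Martin's Axiom rules out an isomorphism. A third is the existence of an uncountable \emph{strong $Q$-sequence} (see Stepr\=ans~\cite{Steprans}), that is, an almost disjoint family of subsets of $\omega$ for which every choice of subsets of its members is traced, modulo finite sets, by a single set. Chodounsk\'y~\cite{Chodounsky} proved that these three statements are jointly consistent. Later, Chodounsk\'y, Dow, Hart, and de Vries~\cite{CDHV} showed that an isomorphism would also yield a nontrivial automorphism of $\Pow(\omega)/\fin$.

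One might instead try to tell $\omega^*$ and $\omega_1^*$ apart by the Tukey types of their points. Benhamou, Moore, and Serafin~\cite{BMS} found an obstacle to this approach: in a model of Cancino and Zapletal, all nonprincipal ultrafilters over $\omega$ and all uniform ultrafilters over $\omega_1$ have the same Tukey type. They left open the possibility that the consequences of an isomorphism can still be used to distinguish the two kinds of ultrafilters. We make such a comparison using Rudin-Keisler images in place of Tukey types, and obtain a negative answer in ZFC.

\begin{theorem*}
The algebras $\Pow(\omega)/\fin$ and $\Pow(\omega_1)/\fin$ are not isomorphic.
\end{theorem*}

The proof is elementary. A homeomorphism $h\colon\omega_1^*\to\omega^*$ allows us to attach to each $s\colon\omega_1\to\omega$ a \emph{companion} $b\colon\omega\to\omega$, whose fibers correspond to those of $s$. The Rudin-Keisler images $s_*q$ and $b_*h(q)$ are then equal for every uniform ultrafilter $q$ over $\omega_1$. Our main lemma gives a condition under which this equality extends to ultrafilters concentrating on countable sets. A first application of the lemma yields a function $t\colon\omega_1\to\omega$ which induces $h$ at uncountably many ultrafilters, concentrating on disjoint countable sets. A second application shows that the companion of $t$ has more fixed points than any companion can have.

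Two features of $\omega_1$ enter the argument, and both are familiar from the earlier work. A set which meets each piece of a countable partition in a finite set is countable; this underlies the proof that $\mathfrak d=\aleph_1$. Subsets of disjoint sets can be glued together; this is the source of the strong $Q$-sequence. The new step is to play the two against each other, by choosing a function $s$ whose values lie in the strong $Q$-sequence produced by $h$ itself.

Nothing changes if $\omega$ is replaced by a larger regular cardinal, and we obtain the following.

\begin{theorem*}
Let $\kappa$ be an infinite regular cardinal. Every isomorphism from $\Pow(X)/[X]^{<\kappa}$ onto $\Pow(Y)/[Y]^{<\kappa}$ preserves the cardinality of sets of size at least $\kappa$.
\end{theorem*}

\noindent
Thus for regular $\kappa$ the hypothesis of cardinality preservation, which appears in the work of Larson and McKenney~\cite{LM} on automorphisms of these algebras, is automatic. The method also applies to spaces which are not discrete.

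\begin{theorem*}
Noncompact, locally compact metrizable spaces with homeomorphic \v{C}ech-Stone remainders have the same weight.
\end{theorem*}

Section~\ref{sec:prelim} fixes notation and proves a separation lemma for sequences of ultrafilters. The Katowice problem is solved in section~\ref{sec:main}. The second and third theorems are proved in sections~\ref{sec:card} and~\ref{sec:spaces}, and section~\ref{sec:questions} records what our method leaves open.

\section{Preliminaries and a Separation Lemma}\label{sec:prelim}

Throughout, $\kappa$ is an infinite regular cardinal. A reader interested only in the Katowice problem may take $\kappa=\omega$ and stop at the end of section~\ref{sec:main}. We write $f[A]$ and $f^{-1}[A]$ for images and preimages, and $\Fix(f)$ for $\{x\mid f(x)=x\}$.

\subsection{Quotient algebras and ultrafilters}

For a set $X$, let
\[
\Bcal_\kappa(X):=\Pow(X)/[X]^{<\kappa}.
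\]
We write $A\subseteq^*B$ if $|A\setminus B|<\kappa$, and $A=^*B$ if $|A\mathbin{\triangle}B|<\kappa$. Since $\kappa$ is regular, the union of fewer than $\kappa$ sets represents their supremum in $\Bcal_\kappa(X)$.

Let $U_\kappa(X)$ be the set of ultrafilters over $X$ all of whose members have size at least $\kappa$. This is the Stone space of $\Bcal_\kappa(X)$. An ultrafilter over $X$ is \emph{uniform} if all of its members have size $|X|$.

Given an isomorphism from $\Bcal_\kappa(X)$ onto $\Bcal_\kappa(Y)$, we choose maps
\[
\Phi\colon\Pow(X)\to\Pow(Y),\qquad \Psi\colon\Pow(Y)\to\Pow(X)
\]
representing it and its inverse. These maps preserve Boolean operations and are inverse to each other modulo $=^*$. They induce a bijection $h\colon U_\kappa(X)\to U_\kappa(Y)$ satisfying
\[
A\in q\iff\Phi(A)\in h(q),\qquad B\in h(q)\iff\Psi(B)\in q.
\]

If $q$ is an ultrafilter over $X$ and $f\colon X\to Y$, the \emph{Rudin-Keisler image} of $q$ under $f$ is $f_*q:=\{B\subseteq Y\mid f^{-1}[B]\in q\}$. It depends only on the restriction of $f$ to any given member of $q$, and $(g\circ f)_*q=g_*f_*q$. We need two classical facts.

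\begin{fact}[Kat\v{e}tov~\cite{Katetov}; see {\cite[Thm.~9.2]{CN}}]\label{fact:fix}
If $p$ is an ultrafilter over $X$ and $f\colon X\to X$ satisfies $f_*p=p$, then $\Fix(f)\in p$.
\end{fact}

\begin{fact}[see {\cite[Thm.~II.1.2]{Kunen}}]\label{fact:ad}
A set of size $\kappa^+$ has a family of $\kappa^{++}$ subsets of size $\kappa^+$ whose pairwise intersections have size at most $\kappa$.
\end{fact}

\subsection{Separating pairs of ultrafilters}

In the next two lemmas the ultrafilters are arbitrary; in particular, they may be principal.

\begin{lemma}\label{lem:free}
Let $\Gamma\subseteq\kappa^+$ have size $\kappa^+$. For $\alpha\in\Gamma$, let $u_\alpha$ be an ultrafilter over $\kappa^+$ with $\{\alpha\}\notin u_\alpha$. Then there is $\Delta\subseteq\Gamma$ of size $\kappa^+$ such that $\Delta\notin u_\alpha$ for every $\alpha\in\Delta$.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma_0:=\{\alpha\in\Gamma\mid u_\alpha\text{ is uniform}\}$ has size $\kappa^+$. Apply fact~\ref{fact:ad} to $\Gamma_0$. A uniform ultrafilter contains at most one of the resulting $\kappa^{++}$ sets, so one of these sets belongs to no $u_\alpha$ with $\alpha\in\Gamma_0$. Let $\Delta$ be this set.

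Suppose next that some set $C$ of size at most $\kappa$ belongs to $u_\alpha$ for $\kappa^+$-many $\alpha$. Then $\Delta:=\{\alpha\in\Gamma\setminus C\mid C\in u_\alpha\}$ is as required.

If neither case holds, we recursively choose $\alpha_i\in\Gamma$ and $C_i\in u_{\alpha_i}$ with $|C_i|\le\kappa$, for $i<\kappa^+$. At stage $i$, the set
\[
R_i:=\bigcup_{j<i}\bigl(C_j\cup\{\alpha_j\}\bigr)
\]
has size at most $\kappa$. Since both cases fail, there is $\alpha_i\in\Gamma\setminus(\Gamma_0\cup R_i)$ with $R_i\notin u_{\alpha_i}$. Choose $C_i\in u_{\alpha_i}$ of size at most $\kappa$ and disjoint from $R_i\cup\{\alpha_i\}$. The set $\Delta:=\{\alpha_i\mid i<\kappa^+\}$ has size $\kappa^+$ and is disjoint from every $C_i$.
\end{proof}

From now on we use the notation
\[
W:=\kappa^+\times\kappa,\qquad H_\alpha:=\{\alpha\}\times\kappa\quad(\alpha<\kappa^+).
\]
For $\kappa=\omega$, the following is a restricted form of Hu\v{s}ek's small diagonal property~\cite{Husek}.

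\begin{lemma}\label{lem:sep}
Let $\Gamma\subseteq\kappa^+$ have size $\kappa^+$. For $\alpha\in\Gamma$, let $x_\alpha\ne y_\alpha$ be ultrafilters over $W$ with $H_\alpha\in x_\alpha$. Then there is $Z\subseteq W$ such that $Z\in x_\alpha\setminus y_\alpha$ for $\kappa^+$-many $\alpha\in\Gamma$.
\end{lemma}

\begin{proof}
By shrinking $\Gamma$, we may assume that $H_\alpha\in y_\alpha$ holds either for all $\alpha\in\Gamma$ or for none. In the first case, choose $Z_\alpha\subseteq H_\alpha$ in $x_\alpha\setminus y_\alpha$ and put $Z:=\bigcup_{\alpha\in\Gamma}Z_\alpha$. This works because $Z\cap H_\alpha=Z_\alpha$.

In the second case, let $u_\alpha$ be the image of $y_\alpha$ under the projection $W\to\kappa^+$. Then $\{\alpha\}\notin u_\alpha$. If $\Delta$ is given by lemma~\ref{lem:free}, then $Z:=\Delta\times\kappa$ belongs to $x_\alpha\setminus y_\alpha$ for every $\alpha\in\Delta$.
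\end{proof}

\section{The Katowice Problem}\label{sec:main}

The case $\kappa=\omega$ of the next result is the first theorem of the introduction.

\begin{theorem}\label{thm:main}
For every infinite regular cardinal $\kappa$, the algebras $\Bcal_\kappa(\kappa^+)$ and $\Bcal_\kappa(\kappa)$ are not isomorphic.
\end{theorem}

For the rest of this section, suppose toward a contradiction that there is an isomorphism from $\Bcal_\kappa(W)$ onto $\Bcal_\kappa(\kappa)$. Let
\[
\Phi\colon\Pow(W)\to\Pow(\kappa),\quad\Psi\colon\Pow(\kappa)\to\Pow(W),\quad h\colon U_\kappa(W)\to U_\kappa(\kappa)
\]
be the associated maps. Put $E_\alpha:=\Phi(H_\alpha)$, a subset of $\kappa$ of size $\kappa$.

\subsection{Companions}

\begin{definition}
A function $b\colon\kappa\to\kappa$ is a \emph{companion} of $s\colon W\to\kappa$ if
\[
b^{-1}[\{k\}]=^*\Phi\bigl(s^{-1}[\{k\}]\bigr)\quad\text{for every }k<\kappa.
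\]
\end{definition}

\begin{lemma}\label{lem:comp}
Every $s\colon W\to\kappa$ has a companion. Moreover, if $b$ is a companion of $s$, then:
\begin{enumerate}
\item\label{comp:small} $s^{-1}[z]=^*\Psi(b^{-1}[z])$ for every $z\in[\kappa]^{<\kappa}$;
\item\label{comp:all} $|s^{-1}[z]\mathbin{\triangle}\Psi(b^{-1}[z])|\le\kappa$ for every $z\subseteq\kappa$;
\item\label{comp:fix} $|\Psi(\Fix(b))|\le\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S_k:=s^{-1}[\{k\}]$. For $n<\kappa$, let $b(n)$ be the least $k$ such that $n\in\Phi(S_k)\cup\{k\}$. Then
\[
b^{-1}[\{k\}]=\bigl(\Phi(S_k)\cup\{k\}\bigr)\setminus\bigcup_{j<k}\bigl(\Phi(S_j)\cup\{j\}\bigr).
\]
Since $\Phi(S_j)\cap\Phi(S_k)=^*\emptyset$ for $j<k$ and $\kappa$ is regular, $b$ is a companion of $s$.

Now let $b$ be any companion of $s$. Item~(\ref{comp:small}) holds because unions of fewer than $\kappa$ sets are suprema, and isomorphisms preserve suprema.

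For the other two items, observe that the sets $S_k$ $(k<\kappa)$ cover $W$. Hence a subset of $W$ which meets every $S_k$ in fewer than $\kappa$ points has size at most $\kappa$.

If $k\in z$, then $b^{-1}[\{k\}]\subseteq b^{-1}[z]$, so $S_k\subseteq^*\Psi(b^{-1}[z])$. If $k\notin z$, then similarly $S_k\cap\Psi(b^{-1}[z])=^*\emptyset$. The observation therefore applies to the symmetric difference in~(\ref{comp:all}).

Finally, $\Fix(b)\cap b^{-1}[\{k\}]\subseteq\{k\}$. Thus $\Psi(\Fix(b))\cap S_k=^*\emptyset$ for every $k$, which gives~(\ref{comp:fix}).
\end{proof}

The exceptional set in~(\ref{comp:all}) depends on $z$, and there are too many sets $z$ to discard all of the exceptional sets at once. The main lemma gets around this by combining $\kappa^+$-many discrepancies into a single $z$.

\begin{lemma}\label{lem:key}
Let $b$ be a companion of $s\colon W\to\kappa$, and let $\Gamma\subseteq\kappa^+$. Suppose that for each $\alpha\in\Gamma$ we are given $q_\alpha\in U_\kappa(W)$ such that
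\[
H_\alpha\in q_\alpha,\qquad s_*q_\alpha\in U_\kappa(\kappa),\qquad E_\alpha\in s_*q_\alpha.
\]
Then $s_*q_\alpha=b_*h(q_\alpha)$ for all but at most $\kappa$-many $\alpha\in\Gamma$.
\end{lemma}

\begin{proof}
For every $z\subseteq\kappa$ we have
\begin{equation}\label{eq:translate}
z\in s_*q_\alpha\iff s^{-1}[z]\in q_\alpha,\qquad
z\in b_*h(q_\alpha)\iff\Psi(b^{-1}[z])\in q_\alpha.
\end{equation}
By lemma~\ref{lem:comp}(\ref{comp:small}), the ultrafilters $s_*q_\alpha$ and $b_*h(q_\alpha)$ contain the same sets of size less than $\kappa$. Hence both belong to $U_\kappa(\kappa)$, and we may define
\[
x_\alpha:=h^{-1}(s_*q_\alpha),\qquad y_\alpha:=h^{-1}\bigl(b_*h(q_\alpha)\bigr).
\]
Since $\Phi(H_\alpha)=E_\alpha\in h(x_\alpha)$, we have $H_\alpha\in x_\alpha$.

Suppose that the conclusion fails, so that $x_\alpha\ne y_\alpha$ for $\kappa^+$-many $\alpha$. By lemma~\ref{lem:sep}, there are $Z\subseteq W$ and $\Delta\subseteq\Gamma$ of size $\kappa^+$ such that $Z\in x_\alpha\setminus y_\alpha$ for all $\alpha\in\Delta$. Put $z:=\Phi(Z)$. For $\alpha\in\Delta$, the set $z$ belongs to $s_*q_\alpha$ and not to $b_*h(q_\alpha)$. By~\eqref{eq:translate},
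\[
s^{-1}[z]\setminus\Psi(b^{-1}[z])\in q_\alpha.
\]
This one set therefore meets $H_\alpha$ for every $\alpha\in\Delta$. It follows that it has size $\kappa^+$, contrary to lemma~\ref{lem:comp}(\ref{comp:all}).
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Choose $s\colon W\to\kappa$ which maps each $H_\alpha$ injectively into $E_\alpha$, and let $b$ be a companion of $s$. For all $\alpha<\kappa^+$ and $k<\kappa$,
\[
E_\alpha\cap b^{-1}[\{k\}]=^*\Phi\bigl(H_\alpha\cap s^{-1}[\{k\}]\bigr)=^*\emptyset.
\]
Since $\kappa$ is regular, $b$ is one-to-one on some $D_\alpha\subseteq E_\alpha$ of size $\kappa$. Fix $g_\alpha\colon\kappa\to\kappa$ such that $g_\alpha\circ b$ is the identity on $D_\alpha$. Choose $p_\alpha\in U_\kappa(\kappa)$ with $D_\alpha\in p_\alpha$, and put $q_\alpha:=h^{-1}(p_\alpha)$.

We have $H_\alpha\in q_\alpha$ because $E_\alpha\in p_\alpha$. By the choice of $s$, the ultrafilter $s_*q_\alpha$ is uniform and contains $E_\alpha$. Lemma~\ref{lem:key} thus gives $\Gamma\subseteq\kappa^+$ of size $\kappa^+$ such that
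\[
s_*q_\alpha=b_*p_\alpha\qquad(\alpha\in\Gamma).
\]

Define $t\colon W\to\kappa$ by $t(w):=g_\alpha(s(w))$ for $w\in H_\alpha$. For $\alpha\in\Gamma$,
\[
t_*q_\alpha=(g_\alpha)_*s_*q_\alpha=(g_\alpha)_*b_*p_\alpha=p_\alpha.
\]
In particular, $t_*q_\alpha$ is uniform and contains $E_\alpha$. Let $c$ be a companion of $t$, and apply lemma~\ref{lem:key} to $t$, $c$, and the same ultrafilters $q_\alpha$ $(\alpha\in\Gamma)$. For $\kappa^+$-many $\alpha$ we obtain
\[
p_\alpha=t_*q_\alpha=c_*h(q_\alpha)=c_*p_\alpha.
\]
For each such $\alpha$, fact~\ref{fact:fix} gives $\Fix(c)\in p_\alpha$, and so $\Psi(\Fix(c))\in q_\alpha$. Consequently $\Psi(\Fix(c))$ meets $\kappa^+$-many of the disjoint sets $H_\alpha$. This contradicts lemma~\ref{lem:comp}(\ref{comp:fix}).
\end{proof}

\section{Isomorphisms Preserve Cardinality}\label{sec:card}

We now pass from the pair $\kappa,\kappa^+$ to arbitrary cardinals. For $\kappa=\omega$, the reduction to the first pair goes back to Frankiewicz~\cite{Frankiewicz}.

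\begin{theorem}\label{thm:card}
Suppose that $\Phi$ represents an isomorphism from $\Bcal_\kappa(X)$ onto $\Bcal_\kappa(Y)$. Then $|\Phi(A)|=|A|$ whenever $A\subseteq X$ and $|A|\ge\kappa$.
\end{theorem}

\begin{proof}
Let $\Psi$ represent the inverse. By symmetry it suffices to prove that $|\Phi(A)|\le|A|$, which we do by induction on $\mu:=|A|$.

Let $\mu=\kappa$, and suppose that $\Phi(A)$ has a subset $B$ of size $\kappa^+$. Then $\Psi(B)\subseteq^*A$ and $\Psi(B)\ne^*\emptyset$, so $|\Psi(B)|=\kappa$. The isomorphism restricts to one between $\Bcal_\kappa(\Psi(B))$ and $\Bcal_\kappa(B)$, contrary to theorem~\ref{thm:main}.

Let $\mu>\kappa$. Well-order $A$ in type $\mu$, and let $A_\xi$ $(\xi<\mu)$ be its proper initial segments. By the induction hypothesis, $B:=\bigcup_{\xi<\mu}\Phi(A_\xi)$ has size at most $\mu$. The set $C:=A\setminus\Psi(B)$ meets each $A_\xi$ in fewer than $\kappa$ points, so its order type is at most $\kappa$. By the first case, $|\Phi(C)|\le\kappa$. Since $\Phi(A)\subseteq^*B\cup\Phi(C)$, we conclude that $|\Phi(A)|\le\mu$.
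\end{proof}

\begin{corollary}\label{cor:class}
Let $\kappa\le\lambda$ and $\kappa'\le\lambda'$ be infinite cardinals, with $\kappa$ and $\kappa'$ regular. Then $\Bcal_\kappa(\lambda)\cong\Bcal_{\kappa'}(\lambda')$ if and only if $\kappa=\kappa'$ and $\lambda=\lambda'$.
\end{corollary}

\begin{proof}
Every subset of $\Bcal_\kappa(\lambda)$ of size less than $\kappa$ has a supremum. A family of $\kappa$ disjoint sets of size $\kappa$ has none, since any upper bound can be strictly decreased by removing from it one point of each member of the family. So the algebra determines $\kappa$, and by theorem~\ref{thm:card} it determines $\lambda$.
\end{proof}

\begin{corollary}
Let $\lambda$ and $\mu$ be distinct infinite cardinals.
\begin{enumerate}
\item The spaces $\lambda^*$ and $\mu^*$ are not homeomorphic.
\item Every autohomeomorphism of $\lambda^*$ maps the set of uniform ultrafilters onto itself.
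\item The Banach spaces $\ell_\infty(\lambda)/c_0(\lambda)$ and $\ell_\infty(\mu)/c_0(\mu)$ are not linearly isometric.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two items follow from theorem~\ref{thm:card} by Stone duality. The third follows from the first and the Banach-Stone theorem, since $\ell_\infty(\lambda)/c_0(\lambda)$ is linearly isometric to $C(\lambda^*)$.
\end{proof}

\section{Remainders of Locally Compact Spaces}\label{sec:spaces}

In this section all spaces are Hausdorff and $\kappa=\omega$, so that $W=\omega_1\times\omega$. If $X$ is locally compact, then $X^*:=\beta X\setminus X$ is compact. For a closed set $C\subseteq X$, put $C^*:=\mathrm{cl}_{\beta X}(C)\setminus X$. For a bounded continuous real function $f$ on $X$, let $\bar f$ be its extension to $\beta X$. We use the following standard facts (see~\cite{Engelking}).
\begin{itemize}
\item Every continuous function $X^*\to[0,1]$ is the restriction of $\bar f$ for some continuous $f\colon X\to[0,1]$.
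\item $\bar f$ vanishes on $C^*$ if and only if $\{x\in C\mid |f(x)|\ge\varepsilon\}$ is compact for every $\varepsilon>0$.
\item If $X$ is normal, then $\mathrm{cl}_{\beta X}(C)$ is canonically homeomorphic to $\beta C$, so $C^*$ is the remainder of $C$.
\end{itemize}

\begin{theorem}\label{thm:spaces}
Let $X$ and $Y$ be locally compact. If $X$ is second countable and $Y$ is the topological sum of uncountably many nonempty spaces, then $X^*$ and $Y^*$ are not homeomorphic.
\end{theorem}

Suppose otherwise, and identify $X^*$ and $Y^*$ with a single space $K$. Fix a continuous surjection $\pi$ from $Y$ onto the discrete space $W$. For $A\subseteq W$, put $[A]:=(\pi^{-1}[A])^*$. The map $A\mapsto[A]$ is a homomorphism from $\Pow(W)$ to the algebra of clopen subsets of $K$. Thus each $x\in K$ determines an ultrafilter
\[
\hat x:=\{A\subseteq W\mid x\in[A]\}
\]
over $W$, which may be principal. Fix also compact sets $L_i$ $(i<\omega)$ covering $X$, each contained in the interior of the next.

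\subsection{Three properties of the remainder}

\begin{lemma}\label{lem:K}
\leavevmode
\begin{enumerate}
\item\label{K:vanish} Let $\mathcal S$ be a countable partition of $W$. A continuous real function on $K$ which vanishes on $[S]$ for every $S\in\mathcal S$ vanishes on $[H_\alpha]$ for all but countably many $\alpha$.
\item\label{K:sep} Suppose that $x_\alpha\in[H_\alpha]$ and $y_\alpha\in\beta X\setminus\{x_\alpha\}$ for $\alpha$ in an uncountable subset of $\omega_1$. Then some continuous $f\colon\beta X\to[0,1]$ satisfies $f(x_\alpha)=1$ and $f(y_\alpha)=0$ for uncountably many $\alpha$.
\item\label{K:open} For each $\alpha$, there is a nonempty open subset $O_\alpha$ of $[H_\alpha]$ such that $\hat x$ is nonprincipal for every $x\in O_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(\ref{K:vanish}), represent the function by a bounded continuous $f$ on $Y$. For $S\in\mathcal S$ and $m\ge1$, the set $\{y\in\pi^{-1}[S]\mid|f(y)|\ge1/m\}$ is compact, so its image under $\pi$ is finite. Hence $f$ is zero on all but countably many fibers of $\pi$.

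For~(\ref{K:sep}), by shrinking the index set we may assume that one of the following holds for all $\alpha$.
\begin{itemize}
\item $y_\alpha\in L_i$, where $i$ is fixed. Take $f$ to be $1$ on $K$ and $0$ on $L_i$.
\item $y_\alpha\in[H_\alpha]$. Choose continuous $f_\alpha\colon Y\to[0,1]$ with $\bar f_\alpha(x_\alpha)=1$ and $\bar f_\alpha(y_\alpha)=0$. There is a continuous $g\colon Y\to[0,1]$ which agrees with $f_\alpha$ on $\pi^{-1}[H_\alpha]$ for each $\alpha$. Let $f$ extend $\bar g\restriction K$.
\item $y_\alpha\in K\setminus[H_\alpha]$. Apply lemma~\ref{lem:free} to the images of the $\hat y_\alpha$ under the projection $W\to\omega_1$, obtaining $\Delta$. Let $f$ extend the characteristic function of $[\Delta\times\omega]$ on $K$.
\end{itemize}

For~(\ref{K:open}), choose a continuous $f\colon Y\to[0,1]$ which is zero outside $\pi^{-1}[H_\alpha]$ and whose restriction to $\pi^{-1}[\{w\}]$, for each $w\in H_\alpha$, has compact support and attains the value $1$. Put $O_\alpha:=\{x\in K\mid\bar f(x)>0\}$. This set is nonempty because $f^{-1}[\{1\}]$ is not compact. It is disjoint from $[W\setminus H_\alpha]$ and from every $[\{w\}]$.
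\end{proof}

\subsection{Companions on a countable dense set}

Fix a countable dense set $N\subseteq X$. Every ultrafilter $p$ over $N$ has a limit $\lim p$ in $\beta X$. For $D\subseteq N$, let $\mathcal U(D)$ be the set of nonprincipal ultrafilters over $N$ which contain $D$.

Call $D\subseteq N$ \emph{sparse} if it is infinite and meets each $L_i$ in a finite set. If $D$ is sparse and $p\in\mathcal U(D)$, then $\lim p\in D^*\subseteq K$, and we write $\hat p$ for $\widehat{\lim p}$. The union of two sparse sets is closed and discrete in the normal space $X$. Consequently, two ultrafilters which contain sparse sets and have the same limit are equal.

For each $\alpha$, fix a sparse set $E_\alpha$ with $E_\alpha^*\subseteq O_\alpha$. To find one, take a continuous $f\colon\beta X\to[0,1]$ which is $0$ on $K\setminus O_\alpha$ and $1$ at some point of $O_\alpha$, and for each $i$ pick a point of $N\setminus L_i$ at which $f>1/2$. Note that for $p\in\mathcal U(E_\alpha)$, the ultrafilter $\hat p$ is nonprincipal and contains $H_\alpha$.

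\begin{lemma}\label{lem:comp2}
For every $s\colon W\to N$ there is $b\colon N\to N$ such that:
\begin{enumerate}
\item\label{comp2:all} for each $z\subseteq N$, there are only countably many $\alpha$ for which some $p\in\mathcal U(E_\alpha)$ satisfies $z\in s_*\hat p\setminus b_*p$;
\item\label{comp2:fix} $\Fix(b)\cap E_\alpha$ is finite for all but countably many $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $N$ without repetitions as $\{k_i\mid i<\omega\}$, and put $S_k:=s^{-1}[\{k\}]$. Choose continuous $u_i\colon X\to[0,1]$ such that $\bar u_i\restriction K$ is the characteristic function of $[S_{k_i}]$. For $j<i$ the product $\bar u_i\bar u_j$ vanishes on $K$, so
\[
M_i:=L_i\cup\bigcup_{j<i}\{x\in X\mid u_i(x)\ge1/2\text{ and }u_j(x)\ge1/2\}
\]
is compact. Let $v_i\colon X\to[0,1]$ be continuous, equal to $0$ on $M_i$, and equal to $1$ outside a compact set. Put
\[
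f_{k_i}:=v_i\cdot\max(0,2u_i-1).
\]
Then $\bar f_k\restriction K$ is the characteristic function of $[S_k]$, and the sets $\{x\mid f_k(x)>0\}$ form a disjoint, locally finite family. For $n\in N$, let $b(n)$ be the unique $k$ with $f_k(n)>0$ if there is one, and $k_0$ otherwise.

For~(\ref{comp2:all}), consider the continuous function $f:=\sum_{k\in z}f_k$, which takes values in $[0,1]$. We have $f\ge f_k$ for $k\in z$ and $f\le1-f_k$ for $k\notin z$. So $\bar f$ agrees with the characteristic function of $[s^{-1}[z]]$ on every $[S_k]$. By lemma~\ref{lem:K}(\ref{K:vanish}), the two agree on $[H_\alpha]$ for all but countably many $\alpha$. For such an $\alpha$, suppose that $p\in\mathcal U(E_\alpha)$ and $z\in s_*\hat p$. Then $\bar f(\lim p)=1$, and therefore $\{n\in N\mid f(n)>0\}\in p$. This set is contained in $b^{-1}[z]$, so $z\in b_*p$.

For~(\ref{comp2:fix}), put $F:=\{k\in N\mid f_k(k)>0\}$, so that $\Fix(b)\subseteq F\cup\{k_0\}$. For $k\in F$, choose a continuous $e_k\colon X\to[0,1]$ with compact support such that $e_k(k)=1$ and $e_k$ vanishes wherever $f_k$ does. The function $e:=\sum_{k\in F}e_k$ is bounded and continuous. Each product $ef_k$ has compact support, so $\bar e$ vanishes on every $[S_k]$. Hence it vanishes on all but countably many $[H_\alpha]$. On the other hand, if $F\cap E_\alpha$ is infinite, then $\bar e$ takes the value $1$ somewhere on $E_\alpha^*\subseteq[H_\alpha]$.
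\end{proof}

\begin{lemma}\label{lem:key2}
Let $s$ and $b$ be as in lemma~\ref{lem:comp2}, and let $\Gamma\subseteq\omega_1$. For $\alpha\in\Gamma$, let $C_\alpha\subseteq E_\alpha$ be an infinite set such that $s_*\hat p\in\mathcal U(E_\alpha)$ for all $p\in\mathcal U(C_\alpha)$. Then for all but countably many $\alpha\in\Gamma$ there is an infinite $D_\alpha\subseteq C_\alpha$ such that $b$ is one-to-one on $D_\alpha$ and $s_*\hat p=b_*p$ for all $p\in\mathcal U(D_\alpha)$.
\end{lemma}

\begin{proof}
We claim that for all but countably many $\alpha\in\Gamma$,
\begin{equation}\label{eq:limits}
\lim s_*\hat p=\lim b_*p\quad\text{for every }p\in\mathcal U(C_\alpha).
\end{equation}
Otherwise, choose a counterexample $p_\alpha$ for uncountably many $\alpha$. Lemma~\ref{lem:K}(\ref{K:sep}) applies to $x_\alpha:=\lim s_*\hat p_\alpha$ and $y_\alpha:=\lim b_*p_\alpha$, and gives a function $f$. The set $z:=\{n\in N\mid f(n)>1/2\}$ then belongs to $s_*\hat p_\alpha\setminus b_*p_\alpha$ for uncountably many $\alpha$, contrary to lemma~\ref{lem:comp2}(\ref{comp2:all}).

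Suppose that $\alpha$ satisfies~\eqref{eq:limits}. The limits there lie in $K$, so $b[C_\alpha]$ is not contained in any $L_i$. We may therefore choose an infinite $D_\alpha\subseteq C_\alpha$ which $b$ maps injectively onto a sparse set. For $p\in\mathcal U(D_\alpha)$, the ultrafilters $s_*\hat p$ and $b_*p$ both contain sparse sets and have the same limit, so they are equal.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:spaces}]
Let $s\colon W\to N$ map each $H_\alpha$ injectively into $E_\alpha$, and let $b$ be given by lemma~\ref{lem:comp2}. Lemma~\ref{lem:key2} applies with $C_\alpha=E_\alpha$, and gives sets $D_\alpha$ for $\alpha$ in an uncountable set $\Gamma$. For $\alpha\in\Gamma$, fix $g_\alpha\colon N\to N$ such that $g_\alpha\circ b$ is the identity on $D_\alpha$. Let $t\colon W\to N$ agree with $g_\alpha\circ s$ on $H_\alpha$ for each $\alpha\in\Gamma$. Then
\[
t_*\hat p=(g_\alpha)_*b_*p=p\qquad(\alpha\in\Gamma,\ p\in\mathcal U(D_\alpha)).
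\]
Let $c$ be given by lemma~\ref{lem:comp2} for $t$, and apply lemma~\ref{lem:key2} to $t$ and $c$ with $C_\alpha=D_\alpha$. For uncountably many $\alpha$ we obtain $p\in\mathcal U(E_\alpha)$ with $c_*p=t_*\hat p=p$. By fact~\ref{fact:fix}, $\Fix(c)\cap E_\alpha$ is infinite for each of these $\alpha$. This contradicts lemma~\ref{lem:comp2}(\ref{comp2:fix}).
\end{proof}

\subsection{The weight of a metrizable space}

\begin{theorem}
Let $X$ and $Y$ be noncompact, locally compact metrizable spaces. If $X^*$ and $Y^*$ are homeomorphic, then $X$ and $Y$ have the same weight.
\end{theorem}

\begin{proof}
A locally compact metrizable space is a topological sum of second countable spaces (see~\cite[Thm.~5.1.27]{Engelking}). Write $X=\bigoplus_{i\in I}X_i$ and $Y=\bigoplus_{j\in J}Y_j$ in this way, with nonempty summands. Put $X_A:=\bigcup_{i\in A}X_i$ for $A\subseteq I$, and define $Y_B$ likewise. Identify both remainders with $K$. Every clopen $V\subseteq K$ has the form $C^*$ for a closed $C\subseteq X$: take $C=\{x\mid f(x)\ge1/2\}$, where $\bar f\restriction K$ is the characteristic function of $V$. The same holds for $Y$.

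For clopen $V\subseteq K$, let $w_X(V)$ be the least infinite cardinal $\mu$ such that $V\subseteq X_A^*$ for some $A\subseteq I$ of size at most $\mu$. Define $w_Y(V)$ similarly. We have $X_A^*=K$ only if $I\setminus A$ is finite, so $w_X(K)=|I|+\aleph_0$ is the weight of $X$. By symmetry, it suffices to prove that $w_Y(V)\le w_X(V)$. We argue by induction on $\mu:=w_X(V)$, and may assume that $V=X_A^*$ with $|A|\le\mu$.

If $\mu=\aleph_0$, write $V=C^*$ with $C$ closed in $Y$. The remainder of $C$ is homeomorphic to that of the second countable space $X_A$. By theorem~\ref{thm:spaces}, $C$ meets only countably many $Y_j$, so $w_Y(V)=\aleph_0$.

If $\mu>\aleph_0$, well-order $A$ in type $\mu$, with proper initial segments $A_\xi$. By the induction hypothesis there is $B\subseteq J$ of size at most $\mu$ such that $X_{A_\xi}^*\subseteq Y_B^*$ for all $\xi<\mu$. Write $V\setminus Y_B^*=C^*$ with $C$ closed in $X_A$. Each $C\cap X_{A_\xi}$ has empty remainder, so it is compact and meets only finitely many summands. Hence $C$ meets only countably many summands. By the first case $w_Y(V\setminus Y_B^*)=\aleph_0$, and therefore $w_Y(V)\le\mu$.
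\end{proof}

\section{Questions}\label{sec:questions}

The regularity of $\kappa$ was used in lemma~\ref{lem:comp} to make $\kappa$-many almost disjoint sets disjoint, and we do not know whether it can be dropped.

\begin{question}
Does ZFC prove that $\Bcal_\kappa(\kappa)\not\cong\Bcal_\kappa(\kappa^+)$ for singular $\kappa$?
\end{question}

To remove regularity from corollary~\ref{cor:class}, one would also have to distinguish the spaces of uniform ultrafilters over different cardinals. This is an old problem; see van Douwen~\cite{vD}.

\begin{question}
Is it consistent that $\Bcal_\kappa(\kappa)\cong\Bcal_\lambda(\lambda)$ for some infinite cardinals $\kappa<\lambda$, for instance $\kappa=\omega$ and $\lambda=\aleph_\omega$?
\end{question}

Our proof of theorem~\ref{thm:spaces} depends on the countable dense set $N$.

\begin{question}
Does theorem~\ref{thm:spaces} hold for every $\sigma$-compact, locally compact space $X$?
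\end{question}

\end{document}
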